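\documentclass[11pt]{article}

\usepackage{cite}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{fullpage}
\usepackage{algorithm}
\usepackage[noend]{algorithmic}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{notn}[theorem]{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}

\title{Bounded Degree Planar Graphs with Optimal Additive Error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to constant factors, the smallest additive error with which a planar graph of bounded degree can approximate the Euclidean plane. The edges of the square grid can be weighted so that the graph distance between any two grid points differs from their Euclidean distance by at most 33. If all weights must equal 1, there is a plane graph on $\Z^2$ of maximum degree 8 in which points at distance $D$ have error $O(\log D)$, and no planar graph does asymptotically better.
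\end{abstract}

\section{Introduction}
Let $G$ be a graph with nonnegative edge weights whose vertices are points in the plane. The \emph{additive error} of a pair $p,q$ is the absolute difference between their shortest-path distance in $G$ and their Euclidean distance. The \emph{stretch factor} of $G$ is the largest ratio of these two distances. The graph is \emph{plane} if its edges, drawn as segments, do not cross.

Most work on plane graphs concerns the stretch factor, with each edge weighted by its Euclidean length. Carmi and Chaitman~\cite{CC} obtained constant stretch with maximum degree 7, and degree 4 was reached later~\cite{BKPX,KPT}. In that setting the error can be proportional to the distance even if the degree is unrestricted: the best stretch factor that can be guaranteed lies between 1.44116~\cite{FKP} and 1.5949~\cite{MCD}. Extra vertices help, but Euclidean lengths still force an unbounded additive error on evenly spread points if the total length is linear~\cite{AK}.

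It is natural to ask how much of this loss is caused by planarity and bounded degree themselves. Two versions of the question have been studied, in which an edge is no longer weighted by its length. In the first, all weights are 1. Pach, Pollack and Spencer~\cite{PPS} constructed, for each $\varepsilon>0$, a graph on $\Z^2$ with error at most $\varepsilon D$ at all large distances $D$, and asked whether the error can be bounded. See~\cite{Ben} for a survey of such questions. In the second version the weights may be chosen freely. Burago and Ivanov~\cite{BI} achieved bounded error with a graph of bounded degree, but their graph is not planar. Among planar graphs, the pinwheel tiling has error $o(D)$~\cite{RS}. Cai, Chen, Du, Filtser, Pettie and Skora~\cite{Squishy} studied weightings of the square grid, under the name \emph{squishy grid problem}, and obtained error $O(D^{8/9})$. This is the best earlier bound for the grid that we know of.

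We settle both versions for planar graphs. With free weights, the error on the square grid can be made at most 33 at all distances (Theorem~\ref{thm:grid}). With unit weights, there is a plane graph on $\Z^2$ of maximum degree 8 with error at most $20\log D+71$ (Theorem~\ref{thm:unit}). Every planar graph with unit weights has error $\Omega(\log D)$, whatever its degree and whether or not its edges cross in the given drawing (Theorem~\ref{thm:lower}). Thus the question of Pach, Pollack and Spencer has a negative answer for planar graphs. We do not resolve it for nonplanar graphs, and we do not improve the stretch factors known for Euclidean edge lengths.

Both constructions also extend to every well-spaced point set in general position, without adding vertices (Corollary~\ref{cor:points}).

Several ideas come from earlier work. Making the weights depend on one coordinate and distributing them evenly, so that their averages trace out the dual norm, is the method of Burago and Ivanov~\cite{BI}. Our contribution there is a planar graph with an exact distance formula that covers all directions at once. The monotone families of potentials in Section~\ref{sec:unit} are related to Tiskin's seaweed braids~\cite{Tiskin} and to Busemann functions in last-passage percolation~\cite{GRS}. The lower bound combines the classical Monge inequality with Schmidt's discrepancy theorem~\cite{Schmidt}. To our recollection, Benjamini has also observed a logarithmic obstruction for ordered sets of sources in plane drawings, and we claim no priority for that idea.

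\begin{notn}
Let $|pq|$ denote Euclidean distance and $\delta_G(p,q)$ shortest-path distance in $G$. If no weights are specified, every edge has weight 1. Logarithms are to base 2.
\end{notn}
\begin{notn}
For $i,j\in\Z$, the \emph{cell} in column $i$ and row $j$ is $[i,i+1]\times[j,j+1]$. Its \emph{main diagonal} joins $(i,j)$ to $(i+1,j+1)$.
\end{notn}
\begin{notn}
A set $P\subset\R^2$ is a \emph{net} if, for some $R$, every point of the plane is within distance $R$ of $P$. A net is \emph{well-spaced} if the distances between its points are bounded away from zero.
\end{notn}

Section~\ref{sec:alg} describes the weighted graph and Section~\ref{sec:err} bounds its error. Sections~\ref{sec:unit} and~\ref{sec:uniterr} do the same for unit weights. Section~\ref{sec:points} transfers both graphs to a given point set, and Section~\ref{sec:lower} proves the lower bound.

\section{Algorithm for constant additive error}\label{sec:alg}
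We start from the square grid and join the center of each cell to its four corners. These diagonal edges keep their Euclidean lengths. The weight of a horizontal edge depends only on its column, and that of a vertical edge only on its row. A short path therefore uses diagonals to cross the expensive columns and rows. We choose the distribution of the weights so that the resulting saving is the Euclidean one. Put
\[
f(u)=\sqrt2-\frac{u}{\sqrt{1+u^2}},\qquad 0\le u\le 1 .
\]
This function decreases from $\sqrt2$ to $1/\sqrt2$. In Algorithm~\ref{alg:weights}, $(x_i)$ is the van der Corput sequence, and $\|x\|$ is the distance from $x$ to the nearest integer.

\begin{algorithm}[htp]
\caption{Weights()}\label{alg:weights}
\begin{algorithmic}[1]
\ENSURE A weighted plane graph $W$ on $\Z^2$ and the cell centers
\FOR{each $i\in\Z$}
  \STATE $x_i\leftarrow\sum_{b\ge0}\bigl(\lfloor i/2^b\rfloor \bmod 2\bigr)\,2^{-b-1}$
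  \STATE $a_i\leftarrow f(2\|x_i\|)$
\ENDFOR
\FOR{each $(i,j)\in\Z^2$}
  \STATE Join $(i,j)$ to $(i+1,j)$ with weight $a_i$
  \STATE Join $(i,j)$ to $(i,j+1)$ with weight $a_j$
  \STATE Join $(i+\frac12,j+\frac12)$ to each corner of its cell with weight $1/\sqrt2$
\ENDFOR
\end{algorithmic}
\end{algorithm}

\textbf{Remark:} The graph $W$ is a triangulation of maximum degree 8, and all its weights lie in $[1/\sqrt2,\sqrt2]$.

\section{Additive error}\label{sec:err}
We first compute distances in $W$ exactly, and then replace the sums in the formula by their averages. For $0\le\lambda\le\sqrt2$, let
\[
\varphi(\lambda)=\int_0^1\min\{\lambda,f(u)\}\,du .
\]

\begin{observation}\label{obs:circle}
As $\lambda$ ranges over $[0,\sqrt2]$, the point $(\varphi(\lambda),\varphi(\sqrt2-\lambda))$ ranges over the part of the unit circle in the closed positive quadrant.
\end{observation}
\begin{proof}
If $\lambda\le1/\sqrt2$, then $\varphi(\lambda)=\lambda$. Otherwise put $\mu=\sqrt2-\lambda$. The derivative $\varphi'(\lambda)$ is the measure of $\{u:f(u)>\lambda\}$, which is $\mu/\sqrt{1-\mu^2}$. Integrating from $1/\sqrt2$ gives $\varphi(\lambda)=\sqrt{1-\mu^2}$. Hence the point is $(\lambda,\sqrt{1-\lambda^2})$ on the first half of the range and $(\sqrt{1-\mu^2},\mu)$ on the second.
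\end{proof}

\begin{lemma}\label{lem:formula}
Let $p,q\in\Z^2$, and let $I$ and $J$ be the sets of columns and of rows that lie between $p$ and $q$. Then
\[
\delta_W(p,q)=\max_{0\le\lambda\le\sqrt2}\Bigl(\sum_{i\in I}\min\{\lambda,a_i\}+\sum_{j\in J}\min\{\sqrt2-\lambda,a_j\}\Bigr).
\]
\end{lemma}
\begin{proof}
Fix $\lambda$. Charge $\min\{\lambda,a_i\}$ for crossing column $i$, and $\min\{\sqrt2-\lambda,a_j\}$ for crossing row $j$. A horizontal or vertical edge weighs at least its charge. A passage between two corners through a cell center weighs $\sqrt2$. It crosses at most one column and one row, so it too weighs at least its charge. A path from $p$ to $q$ crosses every column of $I$ and every row of $J$. Thus the left side is at least the right side.

For the converse, let $A_1\ge\dots\ge A_m$ be the weights of the columns in $I$, and $C_1\ge\dots\ge C_n$ those of the rows in $J$. Set $A_0=C_0=\sqrt2$ and $A_{m+1}=C_{n+1}=0$. Let $k\le\min\{m,n\}$ be the largest index with $A_k+C_k\ge\sqrt2$. Then $A_{k+1}+C_{k+1}\le\sqrt2$, so there is a number
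\[
\lambda\in[A_{k+1},A_k]\cap[\sqrt2-C_k,\sqrt2-C_{k+1}].
\]
Take the $k$ heaviest columns and the $k$ heaviest rows, and pair them in the order in which they are met on the way from $p$ to $q$. There is a monotone path that crosses each pair diagonally, and crosses all other columns and rows by horizontal and vertical edges. Its weight is
\[
k\sqrt2+\sum_{r>k}A_r+\sum_{r>k}C_r=\sum_{r=1}^m\min\{\lambda,A_r\}+\sum_{r=1}^n\min\{\sqrt2-\lambda,C_r\}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:average}
For every $\lambda\in[0,\sqrt2]$ and every finite interval $I$ of integers,
\[
\Bigl|\sum_{i\in I}\min\{\lambda,a_i\}-|I|\,\varphi(\lambda)\Bigr|\le\frac83 .
\]
\end{lemma}
\begin{proof}
Let $g(x)=\min\{\lambda,f(2\|x\|)\}$. This function is continuous, piecewise smooth and 1-periodic, and its mean is $\varphi(\lambda)$. The derivative $f'(u)=-(1+u^2)^{-3/2}$ is increasing and lies in $[-1,0)$. Hence, over one period, $g'$ takes values in $[-2,2]$, has one nondecreasing phase and one nonincreasing phase, and has total variation at most 8. Integrating by parts twice shows that the Fourier coefficients satisfy $|\hat g(h)|\le 2/(\pi^2h^2)$ for $h\ne0$.

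Call $\{jN,\dots,jN+N-1\}$ a \emph{block} if $j\in\Z$ and $N$ is a power of 2. On a block, the low binary digits of $i$ take all possible values and the high digits are constant. The numbers $x_i$ are therefore $N$ equally spaced points modulo 1. Summing the Fourier series over these points cancels every frequency not divisible by $N$, so
\[
\Bigl|\sum_{i\text{ in the block}}g(x_i)-N\varphi(\lambda)\Bigr|\le N\sum_{h\ne0}|\hat g(hN)|\le\frac{2}{3N}.
\]
The maximal blocks in $I$ partition $I$, and there are at most two of each size. The total error is at most $2\cdot\frac23\,(1+\frac12+\frac14+\cdots)=\frac83$.
\end{proof}

\begin{corollary}\label{cor:W}
For all $p,q\in\Z^2$, we have $\bigl|\delta_W(p,q)-|pq|\bigr|\le16/3$.
\end{corollary}
\begin{proof}
By Lemmas~\ref{lem:formula} and~\ref{lem:average}, $\delta_W(p,q)$ is within $16/3$ of $\max_\lambda\bigl(|I|\varphi(\lambda)+|J|\varphi(\sqrt2-\lambda)\bigr)$. By Observation~\ref{obs:circle}, this maximum is $\sqrt{|I|^2+|J|^2}=|pq|$.
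\end{proof}

\begin{theorem}\label{thm:grid}
The edges of the square grid on $\Z^2$ can be given weights in $[0,12]$ so that the resulting graph $G$ satisfies $\bigl|\delta_G(p,q)-|pq|\bigr|\le33$ for all $p,q\in\Z^2$.
\end{theorem}
\begin{proof}
Represent the vertex $(i,j)$ of $W$ by the $3\times3$ \emph{patch} of grid points centered at $(4i,4j)$, and give weight 0 to the edges inside each patch. In coordinates relative to $(4i,4j)$, give weight $2a_i$ to both edges of the path $(1,0),(2,0),(3,0)$, and weight $2a_j$ to both edges of $(0,1),(0,2),(0,3)$. Give weight $\sqrt2$ to every edge of the four paths
\[
(1,1),(2,1),(2,2);\quad (3,1),(3,2),(2,2);\quad (3,3),(2,3),(2,2);\quad (1,3),(1,2),(2,2).
\]
These edges reach all grid points. After the patches are contracted, they form a subdivision of $W$ with all distances multiplied by 4.

Every grid point of the square $[0,4]^2$ is within weighted distance $2\sqrt2$ of one of the four corner patches, and within Euclidean distance $2\sqrt2$ of the center of that patch. Any two corner patches are within weighted distance $4\sqrt2$. The endpoints of each remaining edge are thus already at distance at most $8\sqrt2<12$, and giving that edge weight 12 changes no distance. By Corollary~\ref{cor:W}, the error of any pair is at most $4\cdot\frac{16}{3}+8\sqrt2<33$.
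\end{proof}

\textbf{Remark:} Replacing the zero weights by positive numbers of total sum 1 adds at most 1 to the error. Alternatively, splitting the vertices of $W$ into paths of weight 0 gives a planar graph of maximum degree 3 with the same distances as $W$.

\section{Algorithm for unit weights}\label{sec:unit}
Rounding the weights of $W$ would create errors that accumulate along a path. We proceed in the opposite order. We first construct, for a dense set of directions, integer-valued functions that measure progress in those directions. We then include exactly the diagonals along which none of these functions increases by more than 1.

For $0\le\theta\le\pi/2$, put $u_\theta=(\sin\theta,\cos\theta)$ and $\tau_\theta=(\cos\theta,-\sin\theta)$. Let $w_k=2^{-k}\pi/2$ and $t_k=\tan(w_k/2)$. A \emph{dyadic interval} of depth $k$ is an interval $[jw_k,(j+1)w_k]\subseteq[0,\pi/2]$. Its endpoints are \emph{dyadic angles}, and its lower and upper halves are written $I^-$ and $I^+$.

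Algorithm~\ref{alg:split} assigns a map $\Phi_I=(X_I,Y_I):\Z^2\to\Z^2$ to each dyadic interval $I$. It starts from $I=[0,\pi/2]$, for which $\Phi_I$ is the identity. Informally, the level lines of $X_I$ and $Y_I$ form a skewed grid running in the two extreme directions of $I$. A fraction $\alpha$ of each family is kept. The remaining lines are reconnected into staircases running in the middle direction, and these are handed alternately to $I^-$ and $I^+$.

\begin{algorithm}[htp]
\caption{Split($I$)}\label{alg:split}
\begin{algorithmic}[1]
\REQUIRE A dyadic interval $I$ of depth $k$ and its map $\Phi_I=(X,Y)$
\ENSURE The maps $\Phi_{I^-}$ and $\Phi_{I^+}$
\STATE $\alpha\leftarrow t_{k+1}/t_k$
\STATE $\bar X\leftarrow\lfloor\alpha X\rfloor$ and $\bar Y\leftarrow\lfloor\alpha Y\rfloor$
\STATE $\sigma\leftarrow(X-\bar X)-(Y-\bar Y)$
\STATE $\Phi_{I^-}\leftarrow(\bar X,\,-\lfloor\sigma/2\rfloor)$
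\STATE $\Phi_{I^+}\leftarrow(\lceil\sigma/2\rceil,\,\bar Y)$
\end{algorithmic}
\end{algorithm}

The double-angle formula gives $\alpha=(1-t_{k+1}^2)/2$, so $\sqrt2-1\le\alpha<1/2$. Put $N_I=X_I-Y_I$. Then
\[
N_{I^-}+N_{I^+}=\bar X+\sigma-\bar Y=N_I .
\]
For a dyadic angle $\theta$ we may therefore define the \emph{potential}
\[
B_\theta(x,y)=y+\sum_I N_I(x,y),
\]
where the sum is over any partition of $[0,\theta]$ into finitely many dyadic intervals. In particular, $B_0(x,y)=y$, $B_{\pi/2}(x,y)=x$, and $B_r-B_l=N_{[l,r]}$ for every dyadic interval $[l,r]$.

The \emph{increment} of a function on a horizontal edge, a vertical edge or a main diagonal is its change from the lower or left endpoint to the other endpoint. A cell is \emph{open} if every $B_\theta$ has increment 1 on its main diagonal. Let $H$ be the graph on $\Z^2$ that consists of all grid edges, the main diagonals of the open cells, and the mirror images of these diagonals under $(x,y)\mapsto(-x,y)$. Two diagonals of $H$ may cross. We remove these crossings in Theorem~\ref{thm:unit}.

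\section{Additive error for unit weights}\label{sec:uniterr}
We show that the potentials are nearly linear, and that each of them increases at unit rate along suitable paths of $H$. Let $F=\{(0,0),(1,0),(0,-1)\}$.

\begin{observation}\label{obs:step}
If $\Phi_I(q)-\Phi_I(p)\in F$, then one of $\Phi_{I^-},\Phi_{I^+}$ takes the same value at $p$ and $q$, and the other changes by a vector in $F$. The same holds for $-F$.
\end{observation}
\begin{proof}
Suppose the change is $(1,0)$ or $(0,-1)$. Exactly one of three things happens: $\bar X$ increases by 1, or $\bar Y$ decreases by 1, or $\sigma$ increases by 1. The other two quantities are unchanged. In the last case, exactly one of $\lfloor\sigma/2\rfloor$ and $\lceil\sigma/2\rceil$ increases by 1. Each case gives the assertion. For $-F$, exchange $p$ and $q$.
\end{proof}

\begin{lemma}\label{lem:increments}
The potentials have the following properties.
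\begin{enumerate}
\item On a horizontal edge, the increment of $B_\theta$ is 0 or 1 and is nondecreasing in $\theta$.
\item On a vertical edge, the increment of $B_\theta$ is 0 or 1 and is nonincreasing in $\theta$.
\item On the main diagonal of any cell, the increment of $B_\theta$ is at least 1.
\end{enumerate}
\end{lemma}
\begin{proof}
By Observation~\ref{obs:step} and induction on the depth, the increment of $\Phi_I$ is in $F$ on a horizontal edge and in $-F$ on a vertical edge. The increment of $N_I$ is thus nonnegative in the first case and nonpositive in the second. Since $B_0=y$ and $B_{\pi/2}=x$, the first two properties follow.

Fix a cell, and write $\Delta$ for the increment on its main diagonal. The diagonal is a horizontal step followed by a vertical step, so $\Delta\Phi_I$ belongs to $F\cup(-F)\cup\{(1,1),(-1,-1)\}$. We prove by induction on the depth of $I=[l,r]$ that
\[
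\Delta\Phi_I\ne(-1,-1),\qquad \Delta B_l\ge1,\qquad \Delta B_r\ge1 .
\]

\noindent\textbf{Base case:} For $I=[0,\pi/2]$ we have $\Delta\Phi_I=(1,1)$ and $\Delta B_l=\Delta B_r=1$.

\noindent\textbf{The inductive step:} Let $m$ be the midpoint of $I$, so that $B_m=B_l+N_{I^-}=B_r-N_{I^+}$.
\begin{itemize}
\item \textbf{Case 1:} $\Delta\Phi_I\in F\cup(-F)$. By Observation~\ref{obs:step}, the increments of $\Phi_{I^-}$ and $\Phi_{I^+}$ are in $F\cup(-F)$, and one of them is zero. Hence $\Delta B_m$ equals $\Delta B_l$ or $\Delta B_r$.
\item \textbf{Case 2:} $\Delta\Phi_I=(1,1)$. Then $\Delta\bar X,\Delta\bar Y\in\{0,1\}$, so neither half has increment $(-1,-1)$. Also $\Delta\sigma=\Delta\bar Y-\Delta\bar X\ge-\Delta\bar X$, which implies $\Delta\lfloor\sigma/2\rfloor\ge-\Delta\bar X$. Therefore $\Delta N_{I^-}\ge0$ and $\Delta B_m\ge\Delta B_l$.\qedhere
\end{itemize}
\end{proof}

Call a horizontal edge, vertical edge or main diagonal of $H$ \emph{$\theta$-tight} if $B_\theta$ has increment 1 on it. We orient these edges rightward and upward.

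\begin{lemma}\label{lem:tight}
For every dyadic angle $\theta$, the values of $B_\theta$ at adjacent vertices of $H$ differ by at most 1. Every vertex has an outgoing and an incoming $\theta$-tight edge.
\end{lemma}
\begin{proof}
The first assertion holds for grid edges by Lemma~\ref{lem:increments}, and for main diagonals by definition. Along a diagonal of the other orientation, the change is the difference of a horizontal and a vertical increment, both of which are 0 or 1.

Suppose that neither grid edge leaving $p$ is $\theta$-tight. Consider the cell whose lower left corner is $p$. By monotonicity, $B_{\theta'}$ has increment 0 on its bottom side if $\theta'\le\theta$, and on its left side if $\theta'\ge\theta$. In both cases the increment on the main diagonal is at most 1, and hence equal to 1 by Lemma~\ref{lem:increments}. So the cell is open and its main diagonal is $\theta$-tight. For an incoming edge, apply the same argument to the top and right sides of the cell whose upper right corner is $p$.
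\end{proof}

\begin{lemma}\label{lem:linear}
Let $p\in\Z^2$. For every dyadic interval $I=[l,r]$, we have $|N_I(p)-\langle u_r-u_l,p\rangle|\le5$. For every multiple $\theta$ of $w_k$ in $[0,\pi/2]$, we have $|B_\theta(p)-\langle u_\theta,p\rangle|\le5k$.
\end{lemma}
\begin{proof}
For $I=[l,r]$ of depth $k$ and with midpoint $m$, put
\[
\tilde X_I=t_k\langle\tau_l,p\rangle,\qquad \tilde Y_I=-t_k\langle\tau_r,p\rangle,\qquad \tilde\sigma=(1-\alpha)(\tilde X_I-\tilde Y_I).
\]
Since $\tau_l+\tau_r=2\cos(w_k/2)\tau_m$, we have $\tilde X_I-\tilde Y_I=\langle u_r-u_l,p\rangle$. The identity $(t_k-t_{k+1})\cos(w_k/2)=t_{k+1}$ gives $\tilde\sigma=2t_{k+1}\langle\tau_m,p\rangle$. Consequently
\[
(\tilde X_{I^-},\tilde Y_{I^-})=(\alpha\tilde X_I,-\tilde\sigma/2),\qquad
(\tilde X_{I^+},\tilde Y_{I^+})=(\tilde\sigma/2,\alpha\tilde Y_I).
\]
These are the formulas of Algorithm~\ref{alg:split} without rounding.

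We claim that $X_I(p)$ and $Y_I(p)$ differ from $\tilde X_I$ and $\tilde Y_I$ by at most $5/2$. At depth 0 the differences are zero. Assume the bound for $I$. The errors of $\bar X$ and $\bar Y$ are then at most $\frac52\alpha+1<\frac52$. The two fractional parts in the definition of $\sigma$ have opposite signs, so $|\sigma-\tilde\sigma|\le5(1-\alpha)+1$. The errors of $\lfloor\sigma/2\rfloor$ and $\lceil\sigma/2\rceil$ are therefore at most
\[
\tfrac52(1-\alpha)+1\le\tfrac52(2-\sqrt2)+1<\tfrac52 .
\]
This proves the claim, and with it the first assertion. The second assertion is immediate for $\theta=\pi/2$. For any other multiple of $w_k$, the interval $[0,\theta]$ can be partitioned into at most $k$ dyadic intervals, and we add their errors.
\end{proof}

\begin{lemma}\label{lem:H}
For distinct $p,q\in\Z^2$, we have $\bigl|\delta_H(p,q)-|pq|\bigr|\le10\lceil\log|pq|\rceil+12$.
\end{lemma}
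\begin{proof}
Since $H$ is invariant under $(x,y)\mapsto(-x,y)$, we may assume that both coordinates of $q-p$ are nonnegative. Put $D=|pq|$ and $k=\lceil\log D\rceil$. Then $w_kD\le\pi/2$.

Choose a multiple $\theta$ of $w_k$ such that the angle between $u_\theta$ and $q-p$ is at most $w_k/2$. By Lemmas~\ref{lem:tight} and~\ref{lem:linear},
\[
\delta_H(p,q)\ge B_\theta(q)-B_\theta(p)\ge D\cos(w_k/2)-10k\ge D-1-10k .
\]

For the upper bound we may assume that $p$ and $q$ are opposite corners of a nondegenerate axis-parallel rectangle, since otherwise a straight path has length $D$. For each multiple $\theta$ of $w_k$, let $\Pi_\theta$ be a path of $\theta$-tight edges that starts at $p$ and stops on first reaching the top or right side. Choose $\Pi_0$ vertical and $\Pi_{\pi/2}$ horizontal. There is then a dyadic interval $I=[l,r]$ of depth $k$ such that $\Pi_l$ ends on the top side and $\Pi_r$ ends on the right side.

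Follow $l$-tight edges backward from $q$ until the left or bottom side is reached. In the first case this path joins the left and right sides, so it meets $\Pi_l$. In the second case it joins the bottom and top sides, so it meets $\Pi_r$. Grid edges and main diagonals do not cross, so the paths share a vertex $z$.

The length of a tight path is the increase of its potential. Thus, for some $\theta\in\{l,r\}$,
\begin{align*}
\delta_H(p,q)&\le\bigl(B_\theta(z)-B_\theta(p)\bigr)+\bigl(B_l(q)-B_l(z)\bigr)\\
&\le B_l(q)-B_l(p)+|N_I(z)-N_I(p)|\\
&\le(D+10k)+(w_kD+10)\\
&\le D+10k+12 .
\end{align*}
The third line uses Lemma~\ref{lem:linear}, together with $|u_r-u_l|\le w_k$ and $|pz|\le D$.
\end{proof}

\begin{theorem}\label{thm:unit}
There is a plane graph $G$ with vertex set $\Z^2$, unit weights and maximum degree at most 8 such that $\bigl|\delta_G(p,q)-|pq|\bigr|\le20\log|pq|+71$ for all distinct $p,q\in\Z^2$.
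\end{theorem}
\begin{proof}
Enlarge $H$ by a factor of 2 and subdivide every edge at its midpoint. Two crossing diagonals receive a common midpoint. If a cell has no diagonal, join its center to the midpoint of its bottom side. The result is a plane graph $G$ on $\Z^2$ of maximum degree at most 8.

If a cell has both diagonals, any two of its corners are already adjacent in $H$. The common midpoint therefore creates no shortcut, and $\delta_G(2p,2q)=2\delta_H(p,q)$. Every vertex of $G$ is within two edges, and within Euclidean distance $\sqrt2$, of a point of $2\Z^2$. A pair at distance $D\ge1$ thus corresponds to a pair in $H$ at distance at most $D/2+\sqrt2\le2D$. By Lemma~\ref{lem:H}, its error is at most
\[
2\bigl(10(\log D+2)+12\bigr)+4+2\sqrt2<20\log D+71 .\qedhere
\]
\end{proof}

\section{Bounded degree on a given point set}\label{sec:points}
Both graphs remain plane when their vertices are moved slightly. This lets us draw them on a prescribed set of points.

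\begin{corollary}\label{cor:points}
Let $P$ be a well-spaced net with no three collinear points. There are plane graphs $G_1$ and $G_2$ with vertex set $P$ and maximum degree at most 8, and a constant $\Lambda>0$, such that for all $p,q\in P$:
\begin{enumerate}
\item $G_1$ has positive weights and $\bigl|\delta_{G_1}(p,q)-|pq|\bigr|=O(1)$;
\item $G_2$ has unit weights and $\bigl|\Lambda\,\delta_{G_2}(p,q)-|pq|\bigr|=O(\log(2+|pq|))$.
\end{enumerate}
The constants depend only on the two spacing parameters of $P$.
\end{corollary}
\begin{proof}
Let $T$ be the triangulation of $\Z^2$ that divides each square $[2i,2i+2]\times[2j,2j+2]$ into eight triangles around its center. It contains the graph of Theorem~\ref{thm:unit}. It also contains $W$, enlarged by a factor of 2 and with its horizontal and vertical edges subdivided.

Let every point of the plane be within distance $R$ of $P$, and put $\Lambda=10R$. Enlarge $T$ by a factor of $\Lambda$ and move each vertex along a segment to a point of $P$ within distance $R$. Each triangle initially has width $\Lambda/\sqrt2>2R$. No triangle degenerates during the motion, so we again obtain a triangulation. Draw the two graphs on it. The weights of $W$ are multiplied by $2\Lambda$, and the weight of a subdivided edge is shared equally by its halves.

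Each remaining point of $P$ is interior to a triangle, and each triangle contains a bounded number of them. One corner of the triangle was the midpoint of a side of a $2\times2$ square. Sort the interior points by angle around this corner, and join them in that order by a path of unit weights starting at the corner. This creates no crossing. The corner had degree at most 3 and lies in four triangles, so its degree becomes at most 7. The new paths have bounded length and do not change the old distances. The bounds follow from Corollary~\ref{cor:W} and Theorem~\ref{thm:unit}.
\end{proof}

\section{Lower bound for unit weights}\label{sec:lower}
Planarity makes certain second differences of the distance function nonnegative, and unit weights make them integers. We interpret these integers as the counts of a point set, and apply the following result.

\begin{theorem}[Schmidt~\cite{Schmidt}]\label{thm:schmidt}
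There is a constant $c_0>0$ such that every set $S$ of $n\ge2$ points in $[0,1]^2$ satisfies
\[
\sup_{x,y\in[0,1]}\Bigl|\,\bigl|S\cap([0,x)\times[0,y))\bigr|-nxy\,\Bigr|\ge c_0\log n .
\]
\end{theorem}

\begin{theorem}\label{thm:lower}
There is an absolute constant $c>0$ with the following property. Let $G$ be a planar graph with unit weights whose vertex set $V\subset\R^2$ is a net. The straight-line drawing on $V$ need not be plane. Then there is no constant $C$ such that
\[
\bigl|\delta_G(p,q)-|pq|\bigr|\le c\log(2+|pq|)+C\qquad\text{for all }p,q\in V .
\]
\end{theorem}
\begin{proof}
Take $c=\min\{1,c_0/100\}$ and suppose that such a $C$ exists. Increasing it if necessary, assume that $C\ge1$ and that every point $x$ of the plane has a vertex $\nu(x)$ within distance $C$. Let $D$ be sufficiently large, and put
\[
E=c\log(2+20D)+C,\qquad s=100E,\qquad N=\lfloor D^{3/4}/s\rfloor .
\]
Every pair with $|pq|\le20D$ has error at most $E$. For large $D$, this includes every pair with $\delta_G(p,q)\le10D$. For $0\le i,j\le N$, define
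\[
p_i=\nu(is,0),\qquad q_j=\nu(js,D),\qquad d_{i,j}=\delta_G(p_i,q_j).
\]

\begin{claim}\label{cl:meet}
For $0\le i,j<N$, any shortest path $\Pi$ from $p_i$ to $q_{j+1}$ shares a vertex with any shortest path $\Pi'$ from $p_{i+1}$ to $q_j$.
\end{claim}
\begin{proof}
Suppose that the paths are disjoint. We construct a $K_5$ minor.

Given a polygonal curve, choose points along it at spacing at most $E$, including its endpoints and any prescribed junctions. Join the images under $\nu$ of consecutive points by shortest paths. We call the resulting connected subgraph a \emph{tube} of the curve. Consecutive images are at Euclidean distance at most $3E$, and hence at graph distance at most $4E$. So all vertices of the tube are within distance $6E$ of the curve. In particular, curves at distance at least $s$ have disjoint tubes.

Put $x=is$, $x'=x+s$, $y=js$ and $y'=y+s$. The five branch sets are tubes of the boundary of $[-4D,5D]^2$ and of the four \emph{legs}
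\[
\{x\}\times[-3D,0],\quad\{x'\}\times[-3D,0],\quad\{y\}\times[D,4D],\quad\{y'\}\times[D,4D].
\]
The ten connections are $\Pi$, $\Pi'$, and tubes of the following eight curves:
\begin{itemize}
\item the segments $[x,x']\times\{-D\}$ and $[y,y']\times\{2D\}$;
\item the polygonal path $(x,-2D),(-D,-2D),(-D,3D),(y,3D)$;
\item the polygonal path $(x',-2D),(2D,-2D),(2D,3D),(y',3D)$;
\item the four vertical segments of length $D$ that extend the legs to the outer square.
\end{itemize}
The five branch curves are at distance at least $s$ from one another, and so are the eight connecting curves. Each connecting curve meets two branch curves and is at distance at least $s$ from the other three.

It remains to check $\Pi$ and $\Pi'$. Every vertex $z$ of $\Pi$ satisfies
\begin{equation}\label{eq:ellipse}
|p_iz|+|zq_{j+1}|-|p_iq_{j+1}|\le3E .
\end{equation}
For large $D$, the path $\Pi$ therefore stays within distance $D/2$ of $[0,D]^2$. It misses the outer branch set and the eight connecting tubes, whose curves are at distance at least $D$ from that square.

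Suppose that a vertex $z$ of $\Pi$ lies in the tube of the leg at $x'$. Write $z-p_i=(h,v)$. Then $h\ge s-7E=93E$ and $v\le7E$. The unit vector $e$ from $p_i$ toward $q_{j+1}$ points upward, and its horizontal component has absolute value at most $1/2$. The left side of~\eqref{eq:ellipse} is therefore at least
\[
|p_iz|-\langle z-p_i,e\rangle\ge h/2-7E>3E ,
\]
a contradiction. The same argument at $q_{j+1}$ shows that $\Pi$ misses the tube of the leg at $y$. The path $\Pi'$ is treated symmetrically.

We have five disjoint branch sets and ten disjoint connected subgraphs, one for each pair of branch sets, each meeting only its own pair. Thus $G$ has a $K_5$ minor, contrary to planarity.
\end{proof}

Exchanging the two paths of Claim~\ref{cl:meet} at a common vertex shows that the integer
\[
\mu_{i,j}=d_{i,j+1}+d_{i+1,j}-d_{i,j}-d_{i+1,j+1}
\]
is nonnegative. Next, $d_{i,j}$ is within $3E$ of $\sqrt{D^2+(i-j)^2s^2}$. Since $Ns\le D^{3/4}$, this square root is within $1/8$ of $D+(i-j)^2s^2/(2D)$. The sum of the $\mu_{i,j}$ over $i<I$ and $j<J$ telescopes to $d_{0,J}+d_{I,0}-d_{0,0}-d_{I,J}$. With $M=N^2s^2/D$, we obtain
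\begin{equation}\label{eq:boxes}
\Bigl|\sum_{i<I,\;j<J}\mu_{i,j}-M\frac{IJ}{N^2}\Bigr|\le16E\qquad(0\le I,J\le N).
\end{equation}

Place $\mu_{i,j}$ distinct points in the interior of $[\frac iN,\frac{i+1}N]\times[\frac jN,\frac{j+1}N]$, and let $n$ be the total number of points. By~\eqref{eq:boxes}, $|n-M|\le16E$. For large $D$ we thus have $n\ge\sqrt D/2$, and also $M/N\le s/D^{1/4}\le E$.

For any $x,y\in[0,1]$, round $x$ and $y$ down and up to multiples of $1/N$ and apply~\eqref{eq:boxes}. The number of points in $[0,x)\times[0,y)$ is then within $16E+2M/N\le18E$ of $Mxy$, and so within $34E$ of $nxy$. Theorem~\ref{thm:schmidt} now gives
\[
34\bigl(c\log(2+20D)+C\bigr)=34E\ge c_0\log(\sqrt D/2).
\]
Since $34c<c_0/2$, this fails for large $D$.
\end{proof}

\textbf{Remark:} A scaled copy of a net is again a net. Hence the logarithm in Corollary~\ref{cor:points} cannot be improved for any set $P$ or any choice of $\Lambda$.

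\end{document}
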